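\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\tD}{\tilde{D}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{emp}[thm]{Example}

\begin{document}

\title{Higher Symmetries and Linearizability of Differential Equations in More than Two Independent Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider determined systems of partial differential equations in three or more independent variables whose characteristic cone is irreducible, and normal if there are several unknowns. We prove that one local symmetry of order at least two forces such a system to be linearizable by a point or contact transformation. The only case left out is that of third order symmetries of systems with a cubic cone. We prove a parallel theorem for scalar evolution equations in several space variables.
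\end{abstract}

{\small\noindent\textbf{Mathematics Subject Classification (2020).} Primary 35A30; Secondary 37K10, 58J70.}

\section{Introduction}

Local symmetries of higher order are a standard test of integrability for equations in two independent variables, and large classes of equations have been classified by means of them \cite{MSS, SW}. With more independent variables the picture changes. The higher flows of the KP equation and its relatives involve nonlocal variables, and the symmetry approach has to be rebuilt to accommodate them \cite{MY}. It has long been expected that this is unavoidable: \emph{a nondegenerate equation in more than two independent variables should have no higher local symmetries, unless it is a linear equation in disguise}. This expectation is folklore, usually traced to Vinogradov \cite{Vin}, and part of the problem is to say what ``nondegenerate'' means. Some condition is needed, since one can add a dummy variable to the KdV equation. Less trivial examples were found in \cite{BKMV}. They consist of an equation coupled to its adjoint linearization, so their characteristic polynomials are squares, up to sign.

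The complete results known to us treat one system at a time. Symmetries of all orders were determined for the Navier--Stokes equations by Gusyatnikova and Yumaguzhin \cite{GY}, for the Einstein equations by Anderson and Torre \cite{AT}, for the Yang--Mills equations by Pohjanpelto \cite{Po}, and recently for the three-dimensional incompressible Euler equations by Shevyakov \cite{Sh}. These particular systems have multiple characteristics or gauge freedom, and lie outside the class studied below. General arguments come from physics, namely the Coleman--Mandula theorem \cite{CM} and the theory of degenerative dispersion laws of Zakharov and Schulman \cite{ZS}. They concern perturbations of a free field, and their conclusions are about scattering amplitudes or formal nonlocal normal forms. In this paper we prove the expected statement for arbitrary smooth systems under an explicit open condition on the principal symbol. We assume no Hamiltonian structure, polynomiality or translation invariance.

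Our starting point is the rigidity theorem on which Dubrovin, Liu and Zhang base the uniqueness of tau structures \cite[Theorem A.2]{DLZ}. It says that a semi-Hamiltonian system $u^i_t=A^i(u)u^i_x$ with $\p_iA^i\ne0$ has no symmetries of degree greater than one. They differentiate the symmetry condition with respect to the highest jet variables, and find that a product of three factors vanishes: a nonzero integer, the leading coefficient of the symmetry, and the nonlinearity $\p_iA^i$. We derive a relation of the same kind in several dimensions and read it in the opposite direction. The nonlinearity is now measured by the class of the second variation of the equation modulo the image of its linearization. For a symmetry with symbol $\sigma$, the other two factors merge into the polynomial
\begin{equation}\label{G}
G_\sigma(\xi,\eta)=\sigma(\xi+\eta)-\sigma(\xi)-\sigma(\eta),
\end{equation}
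which is familiar from \cite{ZS, SW}. We show that $G_\sigma$ is not a zero divisor, so the class vanishes. As with the Atiyah class of a complex manifold, this produces a connection, here on the space of solutions. The connection turns out to be flat and of first order, and the Frobenius theorem converts it into a linearizing transformation.

We state the results in Sec.\,\ref{s2}. In Sec.\,\ref{s3} we construct the connection, and in Sec.\,\ref{s4} we integrate it. Sec.\,\ref{s5} lists what remains open. The two facts about $G_\sigma$ that we need are proved in the Appendix.

\section{Definitions and main theorems}\label{s2}

Let $x=(x^1,\dots,x^n)$, $n\ge3$, be the independent variables and let $u=(u^1,\dots,u^m)^T$ be the unknown functions. We write $u_\al$ for the jet coordinates and $D_i$ for the total derivatives. Consider a system of $m$ equations of order $k$,
\begin{equation}\label{eq}
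F(x,u_\al)=0,
\end{equation}
where $F$ is real and smooth. The equations $D^\al F=0$ define its infinite prolongation $\E$. We work near a point $o\in\E$. Functions depend on finitely many coordinates, and neighborhoods are defined by conditions on finitely many coordinates. The linearization of \eqref{eq} on $\E$, its symbol and its characteristic polynomial are
\[
\ell=\sum_{|\al|\le k}\frac{\p F}{\p u_\al}D^\al,\qquad
\sP(\xi)=\sum_{|\al|=k}\frac{\p F}{\p u_\al}\xi^\al,\qquad P(\xi)=\det\sP(\xi).
\]

\begin{dfn}\label{dA}
The system \eqref{eq} is \emph{of type} (A) at $o$ if, at this point, $P$ is irreducible over $\C$ of degree $mk\ge2$ and, when $m\ge2$, the complex cone $P=0$ is nonsingular in codimension one.
\end{dfn}

By Serre's criterion the last condition means that the cone is normal. A scalar equation of second order is of type (A) exactly when its symbol has rank at least three.

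\begin{dfn}\label{dB}
Put $t=x^n$. Let $u_t=K$ be a scalar evolution equation, where $K$ has order $k\ge2$ in the space variables and has symbol $P_0(\xi_1,\dots,\xi_{n-1})$. The equation is \emph{of type} (B) at $o$ if, at this point, $P_0$ is not of the form $l^k$ and, when $k\equiv1\pmod 6$, not of the form $l^{k-1}l'$. Here $l,l'$ denote complex linear forms.
\end{dfn}

Both conditions are open. For type (B) we give $D_n$ and $\xi_n$ the weight $k$, count all orders $|\al|$ with this weight, and put $\sP=P=\xi_n-P_0$. For type (A) a linear change of $x$ makes $\sP(e_n)$ invertible, where $e_n=(0,\dots,0,1)$. So in both cases we may assume that
\[
F=u_{\kappa e_n}-K,\qquad \kappa=k\ \text{ for type (A)},\quad \kappa=1\ \text{ for type (B)},
\]
where $K$ depends only on $x$ and the $u_\al$ with $\al_n<\kappa$, $|\al|\le k$. The variables $x$ and $u_\al$ with $\al_n<\kappa$ are coordinates on $\E$, which we call \emph{internal}.

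\begin{dfn}
A \emph{symmetry} is a column $\vp$ of $m$ functions on $\E$ with $\ell\vp=0$. It has \emph{order $N$ at $o$} if it involves only internal coordinates with $|\al|\le N$, and its derivative with respect to one of those with $|\al|=N$ is nonzero at $o$.
\end{dfn}

\begin{dfn}
The system is \emph{linearizable at $o$} if near $o$ it is taken to a linear system $\sum b_\al(X)U_\al=b(X)$ by an invertible transformation $(x,u)\mapsto(X,U)$, which is a point transformation if $m\ge2$ and a contact transformation if $m=1$.
\end{dfn}

\begin{thm}\label{tA}
Let a system of type {\rm(A)} have a symmetry of order $N\ge2$ at $o$, and let $(mk,N)\neq(3,3)$. Then the system is linearizable at $o$.
\end{thm}

\begin{thm}\label{tB}
Let an equation of type {\rm(B)} have a symmetry of order $N\ge2$ at $o$ whose symbol $\sum_{|\al|=N}\frac{\p\vp}{\p u_\al}\xi^\al$ at $o$ is not proportional to $P_0$ (this is automatic if $N\ne k$). Then the equation is linearizable at $o$. The transformation preserves $t$, and the linear equation is again evolutionary.
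\end{thm}

The second part of the following corollary is a classical counterpart of the Coleman--Mandula theorem.

\begin{cor}\label{cor}
Suppose that a system is of type {\rm(A)} at all points of an open subset of $\E$ and is linearizable at none of them. Then the following hold on this subset.
\begin{itemize}
\item[i)] If $mk\ne3$, every symmetry has order at most one. For $m=1$ it is therefore a contact symmetry.
\item[ii)] If $F$ is an Euler--Lagrange expression, the characteristic of every local conservation law has order at most one on $\E$.
\end{itemize}
\end{cor}

The equations $u_t=u_{xxx}+uu_x$ and $u_{xy}=\sin u$, with a dummy third variable, show that we cannot drop the condition $P_0\ne l^k$ or the irreducibility of $P$. The remaining exceptions are discussed in Remark \ref{rex}.

\section{Higher symmetries and the second variation}\label{s3}

In this section and the next we assume the hypotheses of Theorem \ref{tA} or of Theorem \ref{tB}, and we shrink the neighborhood of $o$ so that they hold at each of its points. Denote by $\A$ the algebra of functions on this neighborhood.

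Let $M$ be the $\A$-module of linear differential expressions in a column $v$, modulo the relations $D^\al\ell v=0$. It is free, and the components of $D^\al v$ with $\al_n<\kappa$ form a basis. Let $M_r$ be spanned by those with $|\al|\le r$. The variation of $a\in\A$ is
\[
\delta a=a'(v)=\sum\frac{\p a}{\p u_\al}D^\al v\in M.
\]
We write elements of $M^{\otimes2}$ and $M^{\otimes3}$ as multilinear expressions in solutions $v,w,z$ of the linearized system. The operators $D_i$ act on them by the Leibniz rule. The second variation $F''(v,w)$ is a symmetric element of $(M^{\otimes2})^m$, of order at most $k$ in each argument.

At a fixed point of $\E$ put $R=\C[\xi]/(P)$, and let $S$ be the $\C[\xi]$-module with generators $v^1,\dots,v^m$ and relations $\sP(\xi)v=0$. The symbol of an element of $M$ at this point lies in $S$. If we filter $M^{\otimes r}$ by the total order, its symbols lie in $S^{\otimes r}$, the tensor product being over $\C$. For $r=2$ we call the two sets of variables $\xi$ and $\eta$. Then $\ell$ acts on symbols as $\sP(\xi+\eta)$, and similarly for $r=3$.

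\begin{lem}\label{lalg}
\begin{itemize}
\item[i)] The module $S^{\otimes r}$ is isomorphic to a nonzero ideal of the domain $R^{\otimes r}$. For $r\ge2$ the symbol of $\ell$ acts injectively on $(S^{\otimes r})^m$.
\item[ii)] If $\Theta\in S^m$ and $\sP(\xi)\Theta=0$, then $\Theta=\sigma(\xi)v$ for a unique $\sigma\in R$.
\item[iii)] Let $\sigma\in R$ be nonzero and homogeneous of degree $N\ge2$. Assume that $(mk,N)\ne(3,3)$ for type {\rm(A)}, and that $\sigma$ is not proportional to $P_0$ for type {\rm(B)}. Then $G_\sigma$ acts injectively on the cokernel of $\sP(\xi+\eta)$ on $(S^{\otimes2})^m$.
\end{itemize}
\end{lem}

\begin{proof}
i) The module $S$ has a free resolution of length one and is annihilated by $P$, so $(P)$ is its only associated prime. Its length at this prime is the order of vanishing of $\det\sP$, which is one. Thus $S$ is torsion free of rank one over $R$, and the first assertion follows. The polynomial $P(\xi+\eta)$ is nonzero in $R\otimes R$, since the hypersurface $P=0$ is not closed under addition. The same then holds for a sum of $r\ge 2$ variables, and multiplication by the adjugate matrix gives the injectivity.

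ii) For $m=1$ we have $S=R$. In general, $v\mapsto\Theta$ is an endomorphism of $S$. It is therefore multiplication by an element of the fraction field that is integral over $R$, and $R$ is normal for $m\ge2$.

iii) By i) the cokernel has projective dimension at most three over $\C[\xi,\eta]$. By the Auslander--Buchsbaum formula its associated primes have height at most three. Its support lies in the \emph{resonance variety}
\begin{equation}\label{res}
P(\xi)=P(\eta)=P(\xi+\eta)=0,
\end{equation}
which has pure codimension three. Hence the associated primes are components of \eqref{res}. By Lemmas \ref{lA} and \ref{lB}, $G_\sigma$ vanishes identically on none of these components.
\end{proof}

We pass from points to $\A$ by the following remark. If a finite linear system with coefficients in $\A$ has a unique solution at every point, then this solution lies in $\A$. Note also that, by i), the operator $\ell$ is injective on $(M^{\otimes r})^m$ for $r\ge2$ and raises the total order by exactly $k$.

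\begin{prp}\label{pG}
There is a unique $\Gamma\in(M^{\otimes2})^m$ such that
\begin{equation}\label{Gam}
\ell\,\Gamma(v,w)+F''(v,w)=0.
\end{equation}
It is symmetric in $v$ and $w$.
\end{prp}

\begin{proof}
Regard the symmetry $\vp$ as a function on the jet space through the internal coordinates. These coordinates and the functions $D^\al F$ form a coordinate system on the jet space. So, after shrinking the neighborhood, Hadamard's lemma gives an identity
\[
F'(\vp)=\Lambda F
\]
with a matrix total differential operator $\Lambda$. Vary it once and restrict to $\E$. We obtain the operator identity
\begin{equation}\label{var1}
\ell\circ\vp'+\dot\ell=\Lambda\circ\ell,\qquad \dot\ell=F''(\vp,\cdot\,).
\end{equation}
Now vary it twice, restrict to $\E$ and impose $\ell v=\ell w=0$. This gives
\begin{equation}\label{var2}
F'''(\vp,v,w)+F''(\vp'v,w)+F''(v,\vp'w)+\ell\vp''(v,w)=\Lambda F''(v,w).
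\end{equation}

The operator $\dot\ell$ has order at most $k$. By \eqref{var1}, the symbol of $\vp'v\in M_N^m$ is annihilated by $\sP(\xi)$. By Lemma \ref{lalg}\,ii) it equals $\sigma(\xi)v$, and $\sigma\neq0$ at every point. In other words, the matrix symbol of $\vp'$ is $\sigma I+\mathsf{Q}\sP$ for some matrix $\mathsf{Q}(\xi)$. It then follows from \eqref{var1} that $\Lambda$ has order $N$ and symbol $\sigma I+\sP\mathsf{Q}$.

Let $L$ be the derivation that acts by $La=a'(\vp)$ on $\A$ and by $L(D^\al v)=D^\al(\vp'v)$ on each argument. It is well defined on $M^{\otimes 2}$ by \eqref{var1}, and it commutes with the $D_i$. Put $T=L-\Lambda$ on $(M^{\otimes2})^m$. Then \eqref{var1} and \eqref{var2} read
\[
T\circ\ell=\ell\circ(L-\vp'),\qquad TF''=-\ell\vp''.
\]
The operator $T$ raises the total order by at most $N$. On symbols, modulo the image of $\sP(\xi+\eta)$, it acts as multiplication by
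\[
\sigma(\xi)+\sigma(\eta)-\sigma(\xi+\eta)=-G_\sigma.
\]

We claim that if $T\Theta$ lies in the image of $\ell$, then so does $\Theta$. Let $\Theta$ have total order at most $r$, and let $T\Theta=\ell\Theta_1$. Then $\Theta_1$ has order at most $r+N-k$. Hence $G_\sigma$ times the order $r$ symbol of $\Theta$ lies in the image of $\sP(\xi+\eta)$. By Lemma \ref{lalg}\,iii) so does the symbol itself, at every point and with a unique preimage. Thus there is $\Theta_2$ such that $\Theta-\ell\Theta_2$ has order at most $r-1$. The element $T(\Theta-\ell\Theta_2)$ is again in the image of $\ell$, and the claim follows by induction on $r$.

Applying the claim to $F''$ we obtain $\Gamma$. Its uniqueness and symmetry follow from the injectivity of $\ell$.
\end{proof}

\begin{emp}
If $F''$ is nonzero and has total order less than $k$, then \eqref{Gam} has no solution. So the equation $u_{tt}=\Delta u+f(u)$ in two or more space dimensions has no symmetry of order $N\ge 2$ where $f''\neq0$. Likewise the Zakharov--Kuznetsov equation $u_t=u_{xxx}+u_{xyy}+uu_x$ has no symmetry of the kind considered in Theorem \ref{tB}. On the other hand, for $u_t=\Delta u+|\nabla u|^2$ we find $\Gamma=-vw$, and the construction of the next section gives $U=e^u$.
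\end{emp}

\section{The flat connection and the linearizing transformation}\label{s4}

From now on we use only the equation \eqref{Gam}. We sum over repeated indices $i,j$.

\begin{lem}\label{lord}
There are unique elements $Y^j\in M_1$ and a unique $m\times m$ matrix $B$ with entries in $M_1$ such that
\begin{equation}\label{YB}
\Gamma(v,w)=Y^j(w)D_jv+B(w)v,
\end{equation}
where $Y^n=0$ for type {\rm(B)}. If $m\ge2$, then $Y^j\in M_0$.
\end{lem}

\begin{proof}
Let $r$ be the order of $\Gamma$ in the argument $v$, and suppose that $r\ge1$. Since $\ell\Gamma=-F''$ has order at most $k$ in $v$, the leading part of $\Gamma$ in $v$ is annihilated by $\sP(\xi)$. Expand $\Gamma$ in a basis of the second factor and apply Lemma \ref{lalg}\,ii) to the coefficients. We get
\[
\Gamma=\sum_{|\al|=r}\gamma^\al(w)D^\al v+\Gamma_1,
\]
where $\Gamma_1$ has order less than $r$ in $v$ and the $\gamma^\al\in M$ are scalars, not all zero. The sum is taken over $\al_n<m\kappa$, so the monomials $\xi^\al$ are linearly independent in $R$.

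Suppose that $r\ge2$. Then the terms of order $r+k-1$ in $v$ cancel in $\ell\Gamma$. These terms are of three kinds:
\begin{itemize}
\item the product of $\sP(\xi)$ with the part of $\Gamma_1$ of order $r-1$;
\item the products of $\gamma^\al(w)$ with the symbols of $[\ell,D^\al]v$;
\item the sum $\sum_\al\xi^\al D_i\gamma^\al(w)\,\p_i\sP(\xi)v$, where $i$ runs over the directions of weight one.
\end{itemize}
Multiply by the adjugate of $\sP(\xi)$. This kills the first term and turns $\p_i\sP(\xi)v$ into $\p_iP(\xi)v$. Let $s$ be the largest order of the $\gamma^\al$, and let $\gamma(\xi,\eta)$ be the order $s$ symbol of $\sum\xi^\al\gamma^\al$. The terms of order $s+1$ in $w$ give
\[
\big(\eta_i\,\p_iP(\xi)\big)\,\gamma(\xi,\eta)\,v=0.
\]
The first factor is nonzero in $R\otimes R$, because $P$ is irreducible and nonlinear. By Lemma \ref{lalg}\,i) we get $\gamma=0$, a contradiction.

Hence $r\le1$, and $\Gamma$ has the form \eqref{YB}. The coefficients are unique, since the $\xi_j$ of weight one are linearly independent in $R$. By symmetry $\Gamma$ has order at most one in $w$, so $Y^j$ and the entries of $B$ lie in $M_1$.

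Let $m\ge2$. Take generic points $\xi,\eta$ of the cone $P=0$, and nonzero vectors $b\in\ker\sP(\xi)$, $b'\in\ker\sP(\eta)$. Let $y^j(\eta,b')$ be the order one symbol of $Y^j$. The symmetry of $\Gamma$ gives
\[
\xi_jy^j(\eta,b')\,b=\eta_jy^j(\xi,b)\,b'.
\]
The vectors $b,b'$ are linearly independent. Otherwise one fixed vector $b$ would satisfy $\sP(\xi)b=0$ on the cone, and hence everywhere, because $k<\deg P$. Therefore $y^j=0$.
\end{proof}

We identify $M$ with the module of contact one-forms on $\E$ by $D^\al v=du_\al-(D_iu_\al)dx^i$. Then $D_i$ acts as the Lie derivative, and $d=\delta+dx^i\wedge D_i$. Define
\[
\omega^j=dx^j+Y^j,\qquad j=1,\dots,n.
\]
These forms are independent, since $\omega^j(D_i)=\delta^j_i$. The sign $\equiv$ will denote congruence modulo $\omega^1,\dots,\omega^n$. For a function $a$ we have
\begin{equation}\label{da}
da\equiv\delta a-Y^jD_ja.
\end{equation}

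\begin{lem}\label{lflat}
We have $d\omega^j\equiv0$, $\ dB\equiv B\wedge B$ and $\ dv\equiv B\wedge v$.
\end{lem}

\begin{proof}
Define a derivation $\nabla$, which introduces a new argument $z$, by
\[
\nabla a=a'(z),\qquad \nabla(D^\al v)=D^\al\Gamma(v,z),\qquad \nabla(D^\al w)=D^\al\Gamma(w,z).
\]
By \eqref{Gam} it respects the relations of $M$, and it commutes with the $D_i$. Applying it to \eqref{Gam} we obtain
\[
-\ell(\nabla\Gamma)=F'''(v,w,z)+F''(\Gamma(v,w),z)+F''(\Gamma(v,z),w)+F''(v,\Gamma(w,z)).
\]
The right hand side is symmetric in $v,w,z$. Since $\ell$ is injective on $(M^{\otimes3})^m$, so is $\nabla\Gamma$.

Write $\Gamma_w=Y^j(w)D_j+B(w)$, and let $\delta_z$ denote the variation of coefficients in the direction $z$. Then
\[
\nabla\Gamma=(\delta_z\Gamma_w)v+\Gamma_w\Gamma_zv+\Gamma_{\Gamma(w,z)}v.
\]
Its symmetry in $w,z$ says that the operator $\delta_z\Gamma_w-\delta_w\Gamma_z+[\Gamma_w,\Gamma_z]$ annihilates $v$. This operator is of first order with scalar leading part. As in the uniqueness part of Lemma \ref{lord}, its coefficients must vanish:
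\[
\delta Y^j=Y^i\wedge D_iY^j,\qquad \delta B=Y^i\wedge D_iB+B\wedge B.
\]
Therefore $d\omega^j=\omega^i\wedge D_iY^j$ and $dB=\omega^i\wedge D_iB+B\wedge B$.

Finally, the symmetry of $\Gamma$ means that $Y^j\wedge D_jv+B\wedge v=0$. Thus $dv=dx^j\wedge D_jv\equiv-Y^j\wedge D_jv=B\wedge v$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{tA} and \ref{tB}]
The forms $\omega^j$, $B$, $v$ involve finitely many coordinates, so the usual Frobenius theorem applies to them. By Lemma \ref{lflat} there are functions $X^1,\dots,X^n$ near $o$ whose differentials span the same system as the $\omega^j$. We normalize them by $D_iX^j=\delta^j_i$ at $o$, and take $X^n=t$ for type (B). The second congruence of the lemma gives an invertible matrix function $\mu$ with $d\mu\equiv B\mu$. The third one gives $d(\mu^{-1}v)\equiv0$. By the Poincar\'e lemma along the leaves $X=\mathrm{const}$, there are columns $U$ and $\Pi_j$ such that
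\begin{equation}\label{cont}
\mu^{-1}v=dU-\Pi_j\,dX^j.
\end{equation}

If $m\ge2$, then $Y^j\in M_0$. So $dX,dU$ span the same space as $dx,du$, and $(x,u)\mapsto(X,U)$ is a point transformation.

If $m=1$, then $dX$, $dU$ and $d\mu$ are combinations of $dx$, $du$ and the differentials of the first derivatives of $u$ of weight one. So $X,U,\mu$ are functions on the space of 1-jets. For type (A), the identity \eqref{cont} holds on this space with $v=du-u_idx^i$. The same is true for type (B) after a change of $\Pi_n$, because $v$ differs from $du-u_idx^i$ by a multiple of $dt=dX^n$. Since $du-u_idx^i$ is a contact form, $(X,U,\Pi)$ is an invertible contact transformation.

It remains to find the transformed system. Let $\tD_j$ be the combinations of the $D_i$ determined by $\tD_jX^i=\delta^i_j$. The new jet coordinates are $U_\al=\tD^\al U$. Write
\[
\ell\circ\mu=\sum_{|\al|\le k}L_\al\tD^\al.
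\]
The matrix $L_{\kappa e_n}$ is invertible near $o$, since it equals $\mu$ at $o$.

Consider the expression $F''(v,w)+\ell\,\Gamma_wv-Y^j(w)D_j\ell v$, in which $\ell w=0$ but $v$ is now unconstrained. It has order at most $k$ in $v$, and it vanishes modulo the relations $D^\al\ell v=0$. Hence it equals $\beta(w)\ell v$ for a matrix $\beta$ with entries in $M$:
\begin{equation}\label{beta}
F''(v,w)+\ell\,\Gamma_wv=Y^j(w)D_j\ell v+\beta(w)\ell v.
\end{equation}
Let $f$ be an arbitrary column of functions of $n$ variables, and put $\psi=\mu f(X)$. We have $d\psi\equiv B\psi$, which by \eqref{da} means that $\psi'(w)=\Gamma_w\psi$. For $v=\psi$ the left hand side of \eqref{beta} is therefore the variation of $\ell\psi$. Using \eqref{da} again, we get $d(\ell\psi)\equiv\beta\,\ell\psi$. Since $\ell\psi=\sum L_\al(\p^\al f)(X)$ and $f$ is arbitrary, it follows that
\[
dL_\al\equiv\beta L_\al\quad\text{for all }\al.
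\]
So the matrices $b_\al=L_{\kappa e_n}^{-1}L_\al$ depend only on $X$.

By \eqref{cont} we have $\tD^\al(\mu^{-1}v)\equiv dU_\al$. The relation $\ell v=0$ now gives $d\big(\sum b_\al(X)U_\al\big)\equiv0$, that is,
\begin{equation}\label{lin}
\sum_{|\al|\le k}b_\al(X)U_\al=b(X)\quad\text{on }\E
\end{equation}
for some $b$. The prolonged transformation is a local diffeomorphism of the space with coordinates $x$, $u_\al$, $|\al|\le k$. Every point of the submanifold $F=0$ of this space lifts to $\E$, so this submanifold is mapped into the one defined by \eqref{lin}. Both have codimension $m$, so they correspond to each other near $o$. For type (B) the equation \eqref{lin} is evolutionary, because $|\al|$ is the weighted order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A symmetry that is not of order at most one has some order $N\ge2$ at some point, so i) follows from Theorem \ref{tA}. For an Euler--Lagrange system the characteristic of a conservation law is a symmetry \cite[Sec.\,5.3]{Ol}. Moreover $mk\ne3$. Otherwise $k$ and $m$ would be odd, and the self-adjointness of $\ell$ would make $\sP$ skew-symmetric, so that $P=0$. Thus ii) follows from i).
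\end{proof}

\section{Conclusion}\label{s5}

For the systems considered here, a single higher symmetry forces linearity, so no nonlinear integrable hierarchy of this kind can consist of local flows. The linearizing transformation is computed from $\Gamma$, and $\Gamma$ is found from $F''$ by division. In particular one does not need to know in advance the infinite family of contact symmetries that enters the criterion of Kumei and Bluman \cite{KB}.

We have not treated reducible or multiple characteristics for type (A), non-normal cones for $m\ge2$, or gauge systems. The examples of \cite{BKMV} show that the statement must change for multiple characteristics. We also do not know whether the two exceptional cases of Remark \ref{rex} are realized by equations that are not linearizable.

\appendix

\section{On three-wave resonances}

All polynomials in this appendix are complex and homogeneous, and $G_\sigma$ is defined by \eqref{G}.

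\begin{lem}\label{lA}
Let $P$ be an irreducible polynomial of degree $d\ge2$ on $\C^n$. Let $\sigma$ have degree $N\ge2$ and not be divisible by $P$. If $(d,N)\neq(3,3)$, then $G_\sigma$ does not vanish identically on any component of the variety \eqref{res}.
\end{lem}

\begin{proof}
Let $C$ be the cone $P=0$. Suppose that $G_\sigma$ vanishes on a component $Z$ of \eqref{res}, which has dimension $2n-3$.

The first projection $Z\to C$ is dominant. Otherwise $Z=W\times C$ for a cone $W$ of dimension $n-2$. Then $P$ would be invariant under translations by $W$, so it would be a binary form, and hence reducible.

Assume first that the span of $\xi,\eta$ lies in $C$ for all $(\xi,\eta)\in Z$. The pairs of linear combinations of such $\xi,\eta$ form an irreducible subset of \eqref{res} containing $Z$. So $Z$ contains $(\xi,\xi)$ for generic $\xi\in C$. But $G_\sigma(\xi,\xi)=(2^N-2)\sigma(\xi)\ne0$, a contradiction.

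In the remaining case, a generic point of $Z$ gives three distinct points $\xi,\eta,\xi+\eta$ of $\mathbb{P}C$ on a line that is not contained in $\mathbb{P}C$. Thus $d\ge3$. Each such line carries finitely many pairs up to scaling, and the lines of $\mathbb{P}^{n-1}$ form a family of dimension $2n-4$. So a generic line occurs.

Restrict to a generic projective plane. It meets $\mathbb{P}C$ in an irreducible curve on which $\sigma\ne0$. The monodromy group of a generic line section of an irreducible plane curve is the full symmetric group \cite[Ch.\,III, \S1]{ACGH}. Hence $G_\sigma$ vanishes for \emph{every} ordered triple of distinct points of the curve on a generic line.

In an affine chart write these points as $p_i=(1,t_i,y_i)$, and put $t_{ij}=t_i-t_j$, $\sigma_i=\sigma(p_i)$. Since $t_{23}p_1+t_{31}p_2=t_{21}p_3$, we have
\[
t_{23}^N\sigma_1+t_{31}^N\sigma_2=t_{21}^N\sigma_3.
\]
Exchanging the indices $1$ and $3$ and adding, we get $(t_{31}^N+t_{13}^N)\sigma_2=0$. So $N$ is odd, and
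\begin{equation}\label{cyc}
t_{23}^N\sigma_1+t_{31}^N\sigma_2+t_{12}^N\sigma_3=0.
\end{equation}

Let $d\ge4$, and take four points on the line. By \eqref{cyc} the bivector $(t_{ij}^N)$ has zero exterior product with the nonzero vector $(\sigma_i)$, so its Pfaffian vanishes. For the cross-ratio $\lambda=t_{12}t_{34}/(t_{13}t_{24})$ this reads
\[
\lambda^N+(1-\lambda)^N=1.
\]
Thus $\lambda$ takes finitely many nonzero values. But $\lambda\to0$ when the line tends to a generic tangent line and $p_1,p_2$ come together, a contradiction.

Let $d=3$. An irreducible plane cubic has a nonsingular flex. Choose the chart so that near the flex the curve is $y=t^3+O(t^4)$, and let $\sigma$ vanish there to order $q\ge0$. For distinct $z_i$ with $z_1+z_2+z_3=0$ there are collinear triples with $t_i=\epsilon z_i+O(\epsilon^2)$. The leading term of \eqref{cyc} gives
\[
z_1^q(z_2-z_3)^N+z_2^q(z_3-z_1)^N+z_3^q(z_1-z_2)^N=0.
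\]
Put $z=(1+h,1-h,-2)$. The term linear in $h$ gives $N=3q$. The identity now reads $A_1^q+A_2^q+A_3^q=0$, where $A_1=z_1(z_2-z_3)^3$ and $A_2,A_3$ are obtained by cyclic permutation. Since $A_1+A_2+A_3=0$ and $A_1/A_2$ is not constant, we must have $q=1$. Then $N=3$, which is the excluded case.
\end{proof}

For type (B) the variety \eqref{res} is the hypersurface $G_{P_0}=0$. The proof of its irreducibility by counting singular points is in the spirit of the argument of Beukers used in \cite{SW}.

\begin{lem}\label{lB}
Let $P_0$ be as in Definition \ref{dB}. Then $G_{P_0}$ is irreducible. If it divides $G_\sigma$ for a nonzero $\sigma$ of degree $N\ge2$, then $\sigma$ is proportional to $P_0$.
\end{lem}

\begin{proof}
Suppose first that $P_0$ has no multiple factors. The part of $G_{P_0}$ of lowest order in $\eta$ is $\eta_i\p_iP_0(\xi)$. In any factorization of $G_{P_0}$, the lowest order part of one factor is therefore independent of $\eta$ and divides all the $\p_iP_0$. It is then constant, and by homogeneity so is the factor.

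Otherwise $P_0$ has an irreducible factor of some multiplicity $b\geq 2$. Put $a=k-b$. By Definition \ref{dB} we have $a\ge1$, and $a\ge2$ if $k\equiv1\pmod6$. Restrict $P_0$ to a generic plane and choose coordinates there with $P_0=\xi_2^b(\xi_1^a+O(\xi_2))$. A factorization of $G_{P_0}$ passes to this plane, and then to the terms of lowest degree in $(\xi_2,\eta_2)$. So we may assume that $P_0=\xi_1^a\xi_2^b$. Then $G_{P_0}$ defines a curve of bidegree $(a,b)$ in $\mathbb{P}^1\times\mathbb{P}^1$, with coordinates $(\xi_1:\eta_1)$ and $(\xi_2:\eta_2)$.

At a singular point of this curve, $P_0$ has the same gradient $g$ at the three vectors $\zeta=\xi,\eta,\xi+\eta$, and
\[
aP_0(\zeta)=g_1\zeta_1,\qquad bP_0(\zeta)=g_2\zeta_2.
\]
If $g=0$, two of the three vectors have the same coordinate equal to zero, and we do not get a point of $\mathbb{P}^1\times\mathbb{P}^1$. If $g\ne0$, the three vectors are nonzero and proportional. So $\eta=\rho\xi$ with $\rho^{k-1}=(1+\rho)^{k-1}=1$, which forces $\rho=e^{\pm2\pi i/3}$ and $k\equiv1\pmod6$. In affine coordinates the curve is
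\[
(1+s_1)^a(1+s_2)^b-1-s_1^as_2^b=0.
\]
Its Hessian determinant at $(\rho,\rho)$ is $ab(1-k)\big((1+\rho)^{-1}-\rho^{-1}\big)^2\ne0$, so these two points are nodes.

If the curve splits into parts of bidegrees $(a_1,b_1)$ and $(a_2,b_2)$, their intersection number $a_1b_2+a_2b_1$ is positive and at most the number of nodes. Hence $k\equiv1\pmod6$, $a,b\ge2$ and $a_1b_2+a_2b_1\le2$. If all four degrees are positive, then $k=4$, which is impossible. If, say, $b_1=0$, then $a_1=1$, $b=2$, and a line $s_1=\mathrm{const}$ passes through both nodes, which is also impossible. So $G_{P_0}$ is irreducible.

Now let $G_\sigma=H\,G_{P_0}$. The terms linear in $\eta$ give $d\sigma=H(\xi,0)\,dP_0$. By Euler's identity $kP_0\,d\sigma=N\sigma\,dP_0$, so $\sigma^k$ is proportional to $P_0^N$. Thus, up to constant factors, $P_0=Q^c$ and $\sigma=Q^e$ for some polynomial $Q$. On the hypersurface $G_{P_0}=0$ we then have
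\[
\big(Q(\xi)^c+Q(\eta)^c\big)^e=\big(Q(\xi)^e+Q(\eta)^e\big)^c.
\]
If $c\neq e$, the difference of the two sides is a nonzero binary form in $Q(\xi)$ and $Q(\eta)$. The irreducible polynomial $G_{P_0}$ must divide one of its linear factors $c_1Q(\xi)+c_2Q(\eta)$. But $G_{P_0}$ vanishes for $\eta=0$ and for $\xi=0$, so $c_1=c_2=0$, a contradiction. Hence $c=e$.
\end{proof}

\begin{rmk}\label{rex}
The exceptions in the two lemmas do occur. For $P=\xi_1^3-\xi_2^2\xi_3$ and $\sigma=\xi_1\xi_2^2$, the points $(t,1,t^3)$ of the cubic are collinear when their parameters sum to zero, and \eqref{cyc} holds with $N=3$. For $P_0=\xi_1^6\xi_2$ and $\sigma=\xi_1^5$, the polynomials $G_{P_0}$ and $G_\sigma$ have the common factor $\xi_1^2+\xi_1\eta_1+\eta_1^2$.
\end{rmk}

\end{document}
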